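\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{A hydra among $3\times 3$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every prime $p$, no algorithm decides whether a finite set of matrices generates $\SL_3(\Z[1/p])$, or whether it generates a subgroup of finite index. It follows that the subgroup membership problem is undecidable for $3\times3$ rational matrices; for $4\times 4$ matrices this is Mihailova's theorem of 1958. The proof stages \emph{Hercules--versus--the--hydra battles} in the $p$--adic projective plane.

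\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 20F10, 20H05, 20G25, 03D35 \\
\emph{Key words and phrases:} membership problem, matrix group, thin group, subgroup distortion, hydra
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hercules runs short of torches}

The Lernaean hydra could only be beaten with fire, and a torch does not last for ever. This article rests on a version of the story in which the supply is finite.

Our \emph{hydra} is a non--zero integer $m$. Hercules pursues it through a finite network of stations. At each station he divides $m$ by a rational number $\kappa>2$ belonging to that station, and the residue of the result modulo $210=2\cdot3\cdot5\cdot7$ determines the road he takes next. He loses if the division leaves a fraction or if there is no road to take. Certain roads lead to victory. Every $\kappa$ will have the prime $211$ in its numerator, so the factors of $211$ in $m$ are his torches.

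Suppose, for instance, that there is one station, that $\kappa=2\cdot 211$, and that even results lead back to the station and odd results lead to victory. Then Hercules wins the battle
$$8\cdot 211^3\ \to\ 4\cdot 211^2\ \to\ 2\cdot 211\ \to\ 1,$$
but against $8\cdot 211^2$ he is one torch short.

\begin{prop}\label{short}
The battle against $m$ visits at most $1+\log_2|m|$ stations. The absolute values of the integers occurring in it sum to at most $2|m|$.
\end{prop}

\begin{proof}
These integers are non--zero, and each is less than half the size of its predecessor.
\end{proof}

So every battle is brief. Nevertheless, the exponents of $2,3,5,7$ can serve as the registers of a computer, as in Conway's work \cite{Conway}. For a suitable network it is therefore undecidable whether Hercules would win \emph{given enough torches}. We will need both the brevity and the undecidability.

\subsection{Undecidability in dimension three}

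The \emph{subgroup membership problem} for a group asks for an algorithm which, given elements $g,g_1,\ldots,g_k$, decides whether $g\in\langle g_1,\ldots,g_k\rangle$. Throughout, $p$ is a prime and
$$\Gamma\ :=\ \SL_3(\Z[1/p]).$$
A subgroup of $\Gamma$ is \emph{thin} when it is Zariski dense in $\SL_3$ and has infinite index in $\Gamma$.

\begin{thm}\label{main}
For every prime $p$ there are a finite set $A\subset\Gamma$, an elementary matrix $e\in\Gamma$, computable sequences $a_n,b_n\in\Gamma$, and an undecidable set $W\subset\mathbb N$, such that the groups $H_n:=\langle A,a_n,b_n\rangle$ have the following properties.
\begin{itemize}
\item If $n\in W$, then $H_n=\Gamma$.
\item If $n\notin W$, then $H_n$ is thin and $e\notin H_n$.
\item Every $H_n$ maps onto every finite quotient of $\Gamma$.
\end{itemize}
\end{thm}

\begin{cor}\label{membership}
The subgroup membership problem is undecidable for $\SL_3(\Z[1/p])$, and so for $\SL_3(\Q)$ and $\GL_3(\Q)$. It is also undecidable whether a finite subset of $\SL_3(\Z[1/p])$ generates the whole group, whether it generates a subgroup of finite index, and whether it generates a thin subgroup.
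\end{cor}

Membership problems for matrices go back to Markov \cite{Markov}, who treated semigroups of $4\times4$ integer matrices. Mihailova \cite{Mihailova} proved subgroup membership undecidable in $F_2\times F_2$, and hence in $\SL_4(\Z)$. In the virtually free group $\SL_2(\Z)$ it is decidable. For \emph{semigroups} of $3\times3$ integer matrices, singular ones allowed, undecidability is due to Paterson \cite{Paterson}. For \emph{groups} of $3\times3$ matrices over $\Z$ or $\Q$ the question has, to our knowledge, remained open; Lohrey's survey \cite{Lohrey} gives the background. Mihailova's method is unavailable there, since $F_2\times F_2$ has no faithful three--dimensional representation.

The problem of telling thin groups from arithmetic ones is discussed by Sarnak \cite{Sarnak}. Detinko, Flannery and Hulpke \cite{DFH} show how to compute the congruence closure of a Zariski dense subgroup of $\Gamma$. By Theorem~\ref{main}, one cannot go on to decide whether the subgroup equals that closure.

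\subsection{Distortion}

Dison and Riley \cite{DR} used a hydra battle to show that very well behaved groups can have subgroups of Ackermannian distortion, and with Brady \cite{BDR} they did the same for hyperbolic groups. Recently Kazachkov \cite{Kazachkov} found subgroups with undecidable membership problem in the right--angled Artin groups of cycles of length at least five, which also contain no $F_2\times F_2$. Theorem~\ref{main} has the following consequence of this type, which concerns the distortion of $\Gamma$ by a change of generators.

\begin{cor}
For generating sets $S$ of $\Gamma$ of cardinality at most $|A|+2$, the word length of $e$ with respect to $S$ is not bounded by any recursive function of the number of digits needed to write down $S$.
\end{cor}

Indeed, such a bound would decide $W$. In our examples the subgroup varies with $n$. We do not know whether a single finitely generated subgroup of $\SL_3(\Q)$ can have non--recursive distortion. Nor does our method reach $\SL_3(\Z)$, as it depends on diagonal matrices of infinite order.

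\subsection{The organisation of the article}

In \cite{DR} a power of a stable letter is carried through a word, and its exponent changes along the way. Here a vector is carried through a product of matrices, and the exponent is the $p$--adic valuation of a ratio of its coordinates.

Section~\ref{networks} provides the network. In Section~\ref{groups} we turn it into a graph labelled by matrices and define $H_n$. Among the labels is an infinite family of conjugate reflections, one for each hydra $m$. In Section~\ref{runs} we see that the $(-1)$--eigenvector of each reflection acts out the battle against $m$ along one particular path, its \emph{run}. In Section~\ref{dead} we prove that a vector which strays from its run never finds its way onto a run again.

Section~\ref{win} treats the case $n\in W$. A victory gives two reflections with the same $(-1)$--eigenvector, hence a transvection, and this forces $H_n=\Gamma$. Section~\ref{lose} treats the case $n\notin W$ by a refinement of Tits' ping--pong argument \cite{TitsFree}. The difficulty there is that a reflection delivers its eigenvector only up to an error, which grows along the run. Errors made near the start of a run are marked by their valuations, so they cannot cancel against anything. Errors made later stay negligible, because battles are brief.

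\section{Battles that compute}\label{networks}

A \emph{network} is a finite set of \emph{stations} together with some \emph{roads}. Each station has a \emph{divisor} $\kappa$, which is $211$, $211q$ or $211/q$ for some $q\in\{2,3,5,7\}$. It has an \emph{entrance $i$} and an \emph{exit $i$} for every $i\in\{0,\ldots,209\}$ such that $\kappa i\in\Z$. A road leads from an exit either to an entrance or to \emph{victory}. No two roads share an exit or an entrance. There is an \emph{initial station}, which has divisor $211$ and which no road enters.

The battle against $m\neq0$ begins at entrance $0$ of the initial station. Suppose Hercules arrives at entrance $i$ of a station with the integer $m$. If
\begin{equation}\label{rule}
m\ =\ \kappa\,(210k+i+j)
\end{equation}
for some $k\in\Z$ and some exit $j$ that has a road, then he takes that road with the integer $m/\kappa$. Otherwise he loses. Define
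$$M_n:=2^n+210\cdot2^n\,\Z,\qquad W:=\{\,n\in\mathbb N\mid \text{Hercules defeats some } m\in M_n\,\}.$$

\begin{prop}\label{network}
There is a network for which $W$ is undecidable and such that, for all $n\in W$, Hercules defeats infinitely many $m\in M_n$.
\end{prop}

\begin{proof}
A \emph{register machine} is a finite directed graph. Each arrow increments a register, decrements one, tests that one is zero, or tests that one is positive. The machine is \emph{deterministic} if any two arrows with the same source are the two opposite tests of one register. It is \emph{reversible} if the same holds for arrows with the same target. By Minsky \cite{Minsky}, there is a deterministic two--register machine for which it is undecidable, given $n$, whether the halting state is reached from the input $(n,0)$. Add a new initial state, with one outgoing arrow testing that the second register is zero.

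We make the machine reversible by recording its history in two more registers, as Morita does in \cite{Morita}. A loop which empties register $3$ while counting in register $4$ is reversible if it is entered by a test that register $4$ is zero and repeated by a test that register $4$ is positive. Let the loop decrement register $3$ twice for each increment of register $4$, with an exit by a zero test before each decrement. After each of the two exits, move register $4$ back to register $3$ by a similar loop. The result is a deterministic and reversible routine that takes $(2k+i,0)$ to $(k,0)$ and finishes at exit $i\in\{0,1\}$. Run backwards, it merges two arrows into one. Insert copies of this merging routine until every original state has at most one incoming arrow.

Now encode the registers as the exponents of $2,3,5,7$ in $m$. Give each non--halting state $s$ a station. Its divisor is $211/q$, $211q$ or $211$ according as $s$ increments, decrements or tests the register belonging to $q$. If $s$ is not initial, give it also a \emph{junction}: a station with divisor $211$ and with a road from its exit $0$ to entrance $0$ of the station of $s$.

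Exit $j$ of the station of $s$ is taken when the new integer is congruent to $j$ modulo $210$, so $j$ determines which arrow $s\to s'$, if any, the machine follows. Lay a road from this exit to entrance $j$ of the junction of $s'$, or to victory if $s'$ is the halting state. By reversibility no two roads share an entrance. As $211\equiv1 \pmod{210}$, a junction is left by exit $0$ whenever the division by $211$ is possible.

Every $m\in M_n$ encodes $(n,0,0,0)$, and its battle simulates the machine until the factors of $211$ run out. So $n\in W$ if and only if the machine halts on $n$, and in that case Hercules defeats $2^n211^k$ for all large $k$.
\end{proof}

We fix this network for the rest of the article.

\section{The groups $H_n$}\label{groups}

\subsection{Constants}

Let $\lambda:=p^{630\cdot11^{20}}$. Let $\nu$ be the $p$--adic valuation, scaled so that $\nu(\lambda)=1$. For matrix and vector entries we use the absolute value $|a|:=2^{-\nu(a)}$, and $\|\cdot\|$ is the maximum norm. (For a hydra $m$, the symbol $|m|$ keeps its usual meaning.) With $R:=10^6$, put
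$$\mu:=\lambda^{1/2},\qquad \gamma:=\lambda^{1/3},\qquad h:=\lambda^{-1/5},\qquad \varepsilon:=\lambda^{R+1/7},$$
$$\varepsilon_j:=\begin{cases}\lambda^{R+11^{-j}}&1\le j\le20,\\ \varepsilon&j=21,22,\end{cases}
\qquad\qquad g_j:=\begin{cases}\gamma&j\text{ odd},\\ \gamma\lambda&j\text{ even}.\end{cases}$$
One more constant, $\theta$, is a negative power of $\lambda$ that will be chosen in Section~\ref{lose}, independently of $n$. All these constants are cubes of powers of $p$.

Define $\Lambda_j:=(210\cdot11^j)^{-1}\Z$ for $j\geq0$. A \emph{class} is a coset of $\Lambda_0$ in $\Q$. For $j\le20$ we have $\nu(\varepsilon_j)\in\Lambda_j\smallsetminus\Lambda_{j-1}$. The valuations of all the other constants are in $\Lambda_0$.

We write $E(t):=(1,t,t^2)$. We write $x\sim y$ when there is $c>0$ such that $|x_i|=c|y_i|$ for all three coordinates.

\subsection{Vertices}

Each vertex of our graph carries a copy of $\Q^3$, a diagonal matrix $\tau$, and some \emph{ports}. A port is a further system of linear coordinates on that $\Q^3$. We call its coordinates $(v_0,v_1,v_2)$ at a \emph{conic port} and $(\alpha,\beta,\eta)$ at a \emph{line port}. Unless a port is mentioned, ``coordinates'' and norms refer to the standard coordinates, in which $\tau$ is diagonal. There are four kinds of vertex.

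\medskip\noindent\emph{The source $G$.} Here $\tau=\diag(1,\lambda,\lambda^2)$. There is a single conic port, given by the standard coordinates. For $m\in\Z$ define
$$f_m(v):=2v_0+\theta\,(v_0-\lambda^{-2m}v_2),\qquad r_m(v):=v-f_m(v)\,E(\lambda^m).$$
As $f_m(E(\lambda^m))=2$, the map $r_m$ is a reflection. Also $\tau^kr_m\tau^{-k}=r_{m+k}$.

\medskip\noindent\emph{Buffers.} Identify $(X,Y,Z)$ with the polynomial $P(z)=Xz^2+Yz+Z$, and let $(\tau P)(z):=\lambda^{-1}P(\lambda z)$. A \emph{line buffer} has two line ports:
\begin{align*}
\text{in--port:}\quad P&=(z-\mu)(\alpha z-\beta)+\eta z,\\
\text{out--port:}\quad P&=(z-1)(\beta z-\mu\alpha)+\eta z.
\end{align*}
We call $\mu$ and $1$ the \emph{roots} of these ports. At both, $\eta=\mu\alpha+Y+\beta$. For $1\le j\le22$, the \emph{conic buffer} $C_j$ is the same, except that both of its ports are made conic by the substitution
\begin{equation}\label{conic}
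\alpha=v_1-g_jv_0,\qquad\beta=v_2-g_jv_1,\qquad\eta=\varepsilon_jv_0.
\end{equation}

\noindent\emph{The converter $D$.} Here $\tau=\diag(1,\lambda^{-1},\lambda)$. There are a conic in--port and a line out--port:
$$(X,Y,Z)=(v_1,\ v_2-hv_1,\ v_0),\qquad(\alpha,\beta,\eta)=\big((Z-Y)/h,\ Z,\ X-Z\big).$$

\noindent\emph{Stations.} For a station with divisor $\kappa$, let $\tau=\diag(\lambda^{-210},\lambda^{-210\kappa},1)$. Its entrances and exits are line ports:
\begin{align*}
\text{entrance $i$:}\quad(\alpha,\beta,\eta)&=(Z,\ \lambda^{\kappa i}Y,\ X-\lambda^{-i}Z),\\
\text{exit $j$:}\quad(\alpha,\beta,\eta)&=(X,\ \lambda^{j}Z,\ Y-\lambda^{\kappa j}Z).
\end{align*}

\subsection{Edges}

An edge joins two ports. It carries a matrix that converts the coordinates of one into those of the other, and the inverse matrix is used in the opposite direction. Between conic ports this matrix is the identity. Between line ports, unless we say otherwise, it is the involution
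$$J(\alpha,\beta,\eta):=(\alpha+\eta/\varepsilon,\ \ \beta+\gamma\eta/\varepsilon,\ \ -\eta).$$

First form the chain
$$G\ \to\ C_1\ \to\ \cdots\ \to\ C_{22}\ \to\ D\ \to\ \text{a line buffer}\ \to\ \text{entrance $0$ of the initial station},$$
entering each buffer and $D$ by the in--port and leaving by the out--port. Next, replace each road by a line buffer. Join its in--port to the exit where the road begins and its out--port to the entrance where the road ends. If the road leads to victory, we call the buffer a \emph{victory buffer} and join its out--port to itself by an edge which is its own reverse, a \emph{mirror}.

Finally, take twelve more line buffers and join their out--ports to entrances $1,\ldots,12$ of the initial station. Join their in--ports in pairs by six \emph{spare edges}, with matrices $JU_1,\ldots,JU_6$. The $U_i\in\SL_3(\Z)$ satisfy $\|U_i-I\|<|\varepsilon|^2$ and will be chosen in Lemma~\ref{dense}.

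No port belongs to two edges.

\subsection{Paths}

A \emph{syllable} at a vertex other than $G$ is a power of its $\tau$. Given $n$, put $d:=210\cdot2^n$. A syllable at $G$ is an expression
\begin{equation}\label{syllable}
r_{m_l}\cdots r_{m_1}\tau^k\qquad(l\ge0,\ \ k\in d\Z,\ \ m_i\in M_n,\ \ m_i\ne m_{i+1}).
\end{equation}
Every element of $\langle\tau^d,r_{2^n}\rangle$ has this form. A \emph{move} applies a syllable and then crosses an edge, and a \emph{path} is a succession of moves. A move is \emph{reduced} unless its syllable is the empty expression and it leaves by the port through which the path has just arrived. A path is reduced when all its moves are. Deleting backtracks makes a path reduced without changing the linear map it defines, though a final syllable may be left over.

All the matrices of ports, edges and syllables are in $\GL_3(\Z[1/p])$, and their determinants are cubes of units. So each product $M$ of them has a \emph{normalisation} $(\det M)^{-1/3}M\in\Gamma$, and normalising respects multiplication.

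Let $H$ be the group of normalised matrices of closed paths at $G$ whose syllables at $G$ are all empty. The graph is finite, so $H$ has a finite generating set $A$. Using the $\tau$ of $G$, define
$$a_n:=\lambda^{-d}\tau^d,\qquad b_n:=-r_{2^n},\qquad H_n:=\langle A,a_n,b_n\rangle.$$
Thus $H_n$ consists of the normalised matrices of the closed paths at $G$, each followed by a final syllable.

The spare edges serve only for the next lemma. The device of adding generators that are prescribed both modulo $N$ and approximately at one place goes back to Margulis and Soifer \cite{MS}.

\begin{lemma}\label{dense}
The group $H$ is Zariski dense in $\SL_3$. The $U_i$ can be chosen so that $H$ maps onto every finite quotient of $\Gamma$.
\end{lemma}

\begin{proof}
Let $H'\le H$ come from the paths that avoid the spare edges, and let $L$ be the identity component of its Zariski closure. The matrix that carries the standard coordinates of $C_1$ to those of $C_2$ has no zero entry. Indeed, each of $z^2,z,1$ has $\eta=1$ and $|\mu\alpha|,|\beta|\le1$ at the out--port of $C_1$. So $v\sim E(g_1)$, and in $C_2$ we get $|\beta|=|g_1\alpha|>|\mu\alpha|>|\eta|$.

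The matrices $\tau$ of $C_1$ and $C_2$ have distinct positive eigenvalues, so their non--trivial powers have no common invariant line or plane. Hence $L$ is irreducible, and so it is $\SL_3$ or a conjugate of $\mathrm{SO}_3$. The eigenvalues of the $\tau$ of a station are not in geometric progression, since $\kappa>2$. So $L=\SL_3$.

By strong approximation \cite{MVW}, a finitely generated Zariski dense subgroup of $\Gamma$ has open closure in $\prod_{q\ne p}\SL_3(\Z_q)$. So the closure of $H'$ contains the kernel of reduction modulo some $N$ prime to $p$. For each $i$, take a closed path that crosses the $i$--th spare edge once and crosses no other. Its normalised matrix is $A_iU_iB_i$, where $A_i,B_i\in\Gamma$ do not depend on $U_1,\ldots,U_6$. The maps $\SL_3(\Z)\to\SL_3(\Z/p^kN)$ are onto. So we can choose the $U_i$ as near to $I$ as required and such that the $A_iU_iB_i$ are congruent modulo $N$ to the six elementary generators of $\SL_3(\Z)$.

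Then $H$ is dense in $\prod_{q\ne p}\SL_3(\Z_q)$. This suffices, because every finite--index subgroup of $\Gamma$ contains a principal congruence subgroup \cite{BMS}.
\end{proof}

\section{Carrying a vector through a battle}\label{runs}

Let $m\ne0$ and $t:=\lambda^m$. We define a path, the \emph{run of $m$}, and follow the vector $u_0:=E(t)$ along it. The run starts at $G$ with the empty syllable.

A buffer polynomial with in--coordinates $(\alpha,t\alpha,\eta)$ is $\alpha(z-\mu)(z-t)+\eta z$. Applying $\tau^m$ gives $\alpha(tz-\mu)(z-1)+\eta z$, whose out--coordinates are again $(\alpha,t\alpha,\eta)$. So the run applies $\tau^m$ in each of $C_1,\ldots,C_{22}$ and leaves by the out--port, and the port coordinates remain $E(t)$.

The vector arrives at $D$ as $(t,t(t-h),1)$. The run applies $\tau^m$ to get $(t,t-h,t)$, whose out--coordinates are $(1,t,0)$.

From now on the port coordinates are proportional to $(1,\lambda^{m'},0)$, where $m'$ is the current integer in the battle against $m$. Such vectors are fixed by $J$, and they pass through line buffers by means of $\tau^{m'}$. On arrival at entrance $i$ of a station, applying $\tau^k$ gives
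$$(X,Y,Z)=\big(\lambda^{-i-210k},\ \lambda^{m'-\kappa i-210\kappa k},\ 1\big).$$
At exit $j$, the two terms of $\eta$ have equal absolute value exactly when $m'=\kappa(210k+i+j)$. This is the rule \eqref{rule}, and the port coordinates are then proportional to $(1,\lambda^{m'/\kappa},0)$. The run makes this move if the exit has an edge.

The run stops at the station where Hercules loses, or on arrival at a victory buffer. Let $u_i$ be the vector on arrival at the $i$--th vertex, which we call \emph{position $i$}. So position $i$ is $C_i$ for $i\le22$, and position $23$ is $D$.

Put $T:=2^{|m|}=\max(|t|,|t|^{-1})$. The letter $c$ will denote various positive constants that do not depend on $m$, $n$ or $\theta$, and $\asymp$ denotes equality up to such factors. From the formulae above,
\begin{equation}\label{sizes}
\begin{aligned}
&\text{for $1\le i\le22$: \ $\|u_i\|\asymp\|u_0\|$, and all coordinates of $u_i$ have size at least $\|u_i\|/cT$;}\\
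&\text{for all $i$: \ all coordinates of $u_i$ have size at least $\|u_i\|/cT^2$ and valuation in $\tfrac1{30}\Z$.}
\end{aligned}
\end{equation}

The brevity of battles enters through the following lemma.

\begin{lemma}\label{growth}
Let $w_{20}$ be any vector at position $20$, and let $w_i$ be its image at position $i\ge20$ of the run. Then
$$\|w_i\|/\|u_i\|\ \le\ c\,T^{15}\,\|w_{20}\|/\|u_{20}\|.$$
\end{lemma}

\begin{proof}
A matrix $M$ multiplies the ratio by at most $\|M\|\,\|M^{-1}\|$. This quantity is at most $c$ for an edge. It is $T^2$ for each of the syllables at $C_{20}$, $C_{21}$, $C_{22}$ and $D$. When the current integer is $m'$, it is $2^{2|m'|}$ at a line buffer and at most $c\,2^{|m'|}$ at a station. By Proposition~\ref{short}, the product of all these is at most $T^8\cdot T^6\cdot c^{1+\log_2|m|}$. The last factor is polynomial in $|m|$, so it is at most a constant times $T$.
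\end{proof}

\section{Vectors that leave their runs}\label{dead}

In this section a vector is considered together with the port through which it has arrived.

\begin{defn}
A vector is \emph{clean} if it has arrived at a line port with $(\alpha,\beta,\eta)\sim(1,\gamma,\varepsilon)$, or has arrived from $C_j$ at a conic port with $v\sim E(g_j)$.

A vector at $G$, at $D$ or at a station is \emph{dead} if it is clean. A vector at a buffer is \emph{dead} if
\begin{equation}\label{deadbuffer}
\alpha\beta\ne0,\qquad|\eta|<\max(|\mu\alpha|,|\beta|),\qquad\nu(\beta/\alpha)\in\Lambda_0\smallsetminus\tfrac12\Z.
\end{equation}
There is one \emph{exceptional} kind of dead vector as well. It has arrived at the out--port of $C_{22}$, and for some negative power $s$ of $\lambda$, the number $\Delta:=\beta-s\alpha$ satisfies
\begin{equation}\label{exceptional}
|\eta|<|\alpha|<|\Delta|<|s\alpha|,\qquad\nu(\Delta/\alpha)\in\tfrac1{30}\Z.
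\end{equation}
\end{defn}

The coordinates of a dead vector are non--zero and their valuations lie in a single class, the \emph{class of the vector}. By \eqref{conic}, at either port of $C_j$,
\begin{equation}\label{entry}
v\sim E(s)\ \text{ and }\ 0\neq|s|\ne|g_j|\quad\Longrightarrow\quad|\beta|=|s\alpha|\ \text{ and }\ |\eta|<|\mu\alpha|.
\end{equation}
It follows that clean vectors are dead at buffers too.

\begin{defn}
Let $K\neq0$. A vector $Ku_i+w$ at position $i\geq 1$ of a run is \emph{close to $Ku_i$} if each coordinate of $w$ is smaller in absolute value than the same coordinate of $Ku_i$. At $D$ we require it to be smaller by a factor of more than $T$.
\end{defn}

\begin{prop}\label{death}
Suppose we make a reduced move, involving no reflection, from a vector $x$ such that either
\begin{enumerate}
\item[(i)] $x$ is dead, of class $\ell+\Lambda_0$; or
\item[(ii)] $x$ is close to $Ku_i$ and is not at a victory buffer, $\ell=\nu(K)$, and the move is not the next move of the run.
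\end{enumerate}
Then the result is dead. Its class is $\ell-\nu(\varepsilon_j)+\Lambda_0$ if the move leaves $C_j$, and is $\ell+\Lambda_0$ otherwise. If the move leaves a buffer other than $C_{22}$, then the result is clean.
\end{prop}

We begin with buffers. Suppose $\alpha\beta\neq0$, $|\mu\alpha|\ne|\beta|$ and $|\eta|<\max(|\mu\alpha|,|\beta|)$. The Newton polygon shows that the two roots of $P$ have distinct valuations. These are
\begin{equation}\label{roots}
\tfrac12\ \text{ and }\ \nu(\beta/\alpha)\ \text{ at the in--port},\qquad 0\ \text{ and }\ \tfrac12-\nu(\beta/\alpha)\ \text{ at the out--port}.
\end{equation}
Applying $\tau^k$ subtracts $k$ from both.

\begin{lemma}\label{buffer}
Suppose the roots of $P$ have distinct finite valuations. Apply $\tau^k$, and leave by a port whose root differs in valuation from both roots of $\tau^kP$. Then the result is clean. Its class contains the valuation of one of the coefficients of $P$, less $\nu(\varepsilon_j)$ if the buffer is $C_j$.
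\end{lemma}

\begin{proof}
At the root of the port, one of the three terms of $\tau^kP$ is strictly the largest. So on departure $|\eta|=\max(|\mu\alpha|,|Y|,|\beta|)$. At a line port, the terms $\eta/\varepsilon$ and $\gamma\eta/\varepsilon$ therefore dominate in the formula for $J$. The factor $U_i^{\pm1}$ on a spare edge is too near the identity to change any of the resulting absolute values. At a port of $C_j$ we have $v_0=\eta/\varepsilon_j$, and the second terms dominate in $v_1=\alpha+g_jv_0$ and $v_2=\beta+g_jv_1$.
\end{proof}

\begin{lemma}\label{line}
Suppose a vector leaves a line port with $\nu(\alpha),\nu(\beta),\nu(\eta)$ in a single coset of $\frac1{30}\Z$, and with $\min(|\alpha|,|\beta|)<|\gamma\eta/\varepsilon|$. Then its image under $J$ satisfies \eqref{deadbuffer} and has class $\nu(\eta)+\Lambda_0$.
\end{lemma}

\begin{proof}
As $\nu(\varepsilon)\notin\frac1{30}\Z$, each of $\alpha+\eta/\varepsilon$ and $\beta+\gamma\eta/\varepsilon$ has a dominant term. In at least one of them it is the second term. So the valuation of their ratio is $\frac13$ or lies in $\Lambda_0\smallsetminus\frac1{30}\Z$. Both are larger than $\eta$.
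\end{proof}

\begin{proof}[Proof of Proposition~\ref{death}]
We go through the vertices. In every case the assertion about classes can be read off from the calculation.

\medskip\noindent\emph{Case: the source.} Here $x\sim E(g_1)$ and the syllable is $\tau^k$ with $k\ne0$. Apply \eqref{entry} with $s=g_1\lambda^k$.

\medskip\noindent\emph{Case: a buffer.} By \eqref{roots}, one root of $P$ has the valuation of the root of the arrival port. It can violate the hypothesis of Lemma~\ref{buffer} only in a move that is not reduced. Under \eqref{deadbuffer} the other root never violates the hypothesis, and in case (ii) it does so only in the next move of the run.

This leaves a single move from an exceptional vector: apply $\tau^{-\nu(s)}$ and leave $C_{22}$ by the in--port. Write the out--coordinates of $x$ as $(\alpha,s\alpha,\eta)+(0,\Delta,0)$. The first summand passes through unchanged, as in Section~\ref{runs}. The second is $\Delta z(z-1)$, and it becomes $\Delta z(z/s-1)$. So on departure the in--coordinates are
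$$\big(\alpha+\Delta/s,\ \ s\alpha,\ \ \eta-\Delta(1-\mu/s)\big).$$
Hence $|v_0|=|\Delta/\varepsilon|$, $|v_1|=|g_{22}v_0|$ and $v_2=s\alpha+g_{22}v_1$. In $C_{21}$ the new coordinates satisfy
$$|\alpha'|=|g_{21}v_0|,\qquad\beta'=s\alpha+(g_{22}-g_{21})v_1,\qquad|\eta'|<|\mu\alpha'|.$$
The valuations of the two terms of $\beta'$ differ modulo $\frac1{30}\Z$. So $\nu(\beta'/\alpha')$ is $\nu(g_{22})$ or lies in $\Lambda_0\smallsetminus\frac1{30}\Z$, and \eqref{deadbuffer} holds.

\medskip\noindent\emph{Case: a station.} On arrival at entrance $i$ we have $|X|=|\lambda^{-i}Z|$, and $\nu(Y/Z)\in\frac13+\Z$ if $x$ is dead. A dead vector arriving at exit $j$ has $|Y|=|\lambda^{\kappa j}Z|$, because $\kappa j<R-1$, and has $\nu(X/Z)\in-\frac13+\Z$. The exponents $i$ of the entrances are distinct modulo $210$, and the exponents $\kappa j$ of the exits are distinct modulo $210\kappa$. So the two terms of $\eta$ at the departure port have equal absolute value only for a non--reduced move or for the next move of the run. For any other move $|\eta|>|\lambda^{R-1}Z|$, while one of $|\alpha|,|\beta|$ is at most $|Z|$. Lemma~\ref{line} applies.

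\medskip\noindent\emph{Case: the converter.} Write $g:=g_{22}$, and recall that $|g|<1<|h|<|\lambda^{-1}|$. After the syllable $\tau^k$ we have one of the following.
$$\begin{array}{lll}
\text{(a)}&x\text{ dead, from the in--port:}&(X,Y,Z)\sim(1,\ h\lambda^{-k},\ \lambda^k/g),\\
\text{(b)}&x\text{ dead, from the out--port:}&(X,Y,Z)\sim(1,\ h\lambda^{-k}/\gamma,\ \lambda^k),\\
\text{(c)}&x\text{ close to $Ku_{23}$, with }m>0:&(X,Y,Z)\sim(1,\ h\lambda^{-k},\ \lambda^{k-m}),\\
\text{(d)}&x\text{ close to $Ku_{23}$, with }m<0:&(X,Y,Z)\sim(1,\ \lambda^{m-k},\ \lambda^{k-m}).
\end{array}$$
Suppose we leave by the out--port. Then $k\ne0$ in (b), and $k\ne m$ in (c) and (d). So $|Z|$ differs from both $|X|$ and $|Y|$. In particular $|\beta|=|Z|\le|\eta|$, and Lemma~\ref{line} applies.

Suppose instead that we leave by the in--port, so that $k\ne0$ in (a), (c) and (d). We arrive at $C_{22}$ with
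$$\alpha=X-gZ,\qquad\beta=Y+(h-g)X,\qquad\eta=\varepsilon Z.$$
In all four cases each of the two sums has a dominant term, and so $|\eta|<|\mu\alpha|$. Moreover $\nu(\beta/\alpha)\in\nu(h)+\frac13\Z$, which gives \eqref{deadbuffer}, except in (d) when $s:=\lambda^{m-k}$ has $|s|>1$.

In that case the result is exceptional. To see this, scale so that $K=1$ and suppose first that $x=u_{23}$. Then $(X,Y,Z)=(t,(t-h)s,t/s)$, and
$$\Delta\ =\ Y+(h-g-s)X+sgZ\ =\ h(t-s).$$
As $s\ne t$, we have $|\Delta|=|h|\max(|s|,|t|)$. Also $|\alpha|=|t|=T$, so \eqref{exceptional} holds. Replacing $u_{23}$ by a vector close to it changes $\Delta$ by less than $|st|/T=|s|$, so \eqref{exceptional} still holds.
\end{proof}

\section{If Hercules can win, then $H_n=\Gamma$}\label{win}

\begin{lemma}\label{transvections}
If $n\in W$, then there are a non--zero $u\in\Q^3$ and linearly independent functionals $\psi,\psi'$ vanishing on $u$ such that $H_n$ contains $I+u\psi$ and $I+u\psi'$.
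\end{lemma}

\begin{proof}
Suppose Hercules defeats $m\in M_n$, and let $u:=E(\lambda^m)$. Let $\rho$ be the linear map given by the run of $m$, continued through the victory buffer and expressed in the coordinates of its out--port. The functional $\phi:=\eta\circ\rho$ vanishes on $u$.

We have $J=I+y\eta$, where $y=(1/\varepsilon,\gamma/\varepsilon,-2)$. So going along the run, across the mirror and back gives the involution
$$\sigma:=\rho^{-1}J\rho=I+(\rho^{-1}y)\,\phi,$$
which fixes $u$. Using $f_m(u)=2$, we calculate that
$$r_m\,\sigma r_m\sigma\ =\ (I-uf_m)\big(I-u\,(f_m\circ\sigma)\big)\ =\ I+f_m(\rho^{-1}y)\,u\phi.$$
This matrix has determinant $1$, so it is in $H_n$. Regarded as arriving at the out--port, $y$ is dead. Proposition~\ref{death} gives $\rho^{-1}y\sim E(g_1)$, and hence $f_m(\rho^{-1}y)\ne0$.

By Proposition~\ref{network}, Hercules defeats some $m'\ne m$ in $M_n$. Repeat the construction for $m'$, obtaining $\rho'$, and conjugate the resulting transvection by $\tau^{m-m'}$. This gives an element $I+u\psi'$ of $H_n$, with $\psi'$ a non--zero multiple of $\eta\circ\rho'\tau^{m'-m}$.

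The vector $y_0=(1,\gamma,0)$ is dead, and $\phi(\rho^{-1}y_0)=0$. Carry $y_0$ back along the run of $m$, apply $\tau^{m'-m}$, and then carry it along the run of $m'$ and across the mirror. All these moves are reduced, so the result is clean by Proposition~\ref{death}. Thus $\psi'(\rho^{-1}y_0)\ne0$, and $\psi'$ is not a multiple of $\phi$.
\end{proof}

That such unipotent subgroups force arithmeticity is well known; compare \cite{Venkataramana,Meiri}. We give the short argument for our setting.

\begin{prop}\label{everything}
If $n\in W$, then $H_n=\Gamma$.
\end{prop}

\begin{proof}
By Lemma~\ref{transvections}, every rational functional vanishing on $u$ has a non--zero multiple $\psi$ such that $I+u\psi\in H_n$. The same is true of every vector in the orbit $H_nu$. By Lemma~\ref{dense} this orbit contains a basis of $\Q^3$. With respect to that basis, $H_n$ contains the six elementary matrices $e_{ij}(a)$ for some integer $a>0$. By a theorem of Tits \cite{TitsCongruence}, these generate a finite--index subgroup of $\SL_3(\Z)$. Since $\GL_3(\Q)$ commensurates $\SL_3(\Z)$, the group $H_n$ contains a finite--index subgroup of $\SL_3(\Z)$ in the standard basis too.

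So the closure of $H_n$ in $\SL_3(\Q_p)$ is open. It is unbounded, as it contains $a_n$. Proper open subgroups of $\SL_3(\Q_p)$ are bounded \cite{Prasad}, so $H_n$ is dense. Therefore
$$\Gamma\ =\ H_n\,\big(\Gamma\cap\SL_3(\Z_p)\big)\ =\ H_n\,\SL_3(\Z),$$
and $H_n$ has finite index in $\Gamma$. It maps onto every finite quotient by Lemma~\ref{dense}, so it is all of $\Gamma$.
\end{proof}

\section{If Hercules cannot win, then $H_n$ is thin}\label{lose}

In this section $n\notin W$, so no run of an $m\in M_n$ reaches a victory buffer. All paths start at $G$, and the \emph{vector of a path} is the image of $E(h)$ under it.

Consider first the effect of a syllable at $G$. If $x\sim E(s)$ and $0\neq|s|\ne|\lambda^m|$, then
\begin{equation}\label{strength}
|f_m(x)|\ =\ |\theta|\max_i|\lambda^{-im}x_i|.
\end{equation}
So in $r_m(x)=x-f_m(x)E(\lambda^m)$ the second term dominates in every coordinate, and $r_m(x)\sim E(\lambda^m)$. Starting from $x\sim E(h)$ or $x\sim E(g_1)$, this applies in turn to each reflection in a syllable \eqref{syllable}.

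Call a path \emph{live} if the syllable of its last departure from $G$ has $l\ge1$ and, from that departure on, the path follows the run of $m:=m_l$. The last reflection $r_m$ is applied to some vector $w_0$, and gives $Ku_0+w_0$ where $K:=-f_m(w_0)$. So if the path ends at position $i$ of the run, its vector is
$$Ku_i+w_i,$$
where $w_i$ is the image of $w_0$ along the run.

The following proposition describes the vectors of all reduced paths. We deduce Theorem~\ref{main} from it before giving its proof.

\begin{prop}\label{invariant}
If $|\theta|$ is large enough, independently of $n$, then the following hold for every non--empty reduced path.
\begin{enumerate}
\item[(i)] If the path is not live, then its vector is dead or is a sum of two dead vectors of different classes. At $G,C_1,\ldots,C_{20}$ it is dead.
\item[(ii)] If the path is live and ends at position $i$, then either its vector is close to $Ku_i$, or $w_i$ is dead and its class is not $\nu(K)+\Lambda_0$. In the latter case, if $i\le20$, that class is contained in $\nu(K)+\Lambda_{i-1}$.
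\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix such a $\theta$. In view of Proposition~\ref{network}, Lemma~\ref{dense} and Proposition~\ref{everything}, only the case $n\notin W$ remains. By Proposition~\ref{invariant}(i), a non--empty reduced path that returns to $G$ has vector $\sim E(g_1)$. After a final syllable the vector is $\sim E(s)$ for some $s$, and the same is true for the empty path. So every $v$ in the orbit $H_nE(h)$ satisfies
$$|v_1|^2=|v_0v_2|.$$
The elementary matrix $e(a)$ that adds $av_0$ to $v_1$ takes $E(h)$ to $(1,h+a,h^2)$. So $e(a)\notin H_n$ whenever $|a|>|h|$. In particular $e:=e(\lambda^{-1})\notin H_n$. Every finite--index subgroup of $\Z[1/p]$ contains such an $a$, so $H_n$ has infinite index in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{invariant}]
We induct on the number of reflections in the path, and then on its length. Call a reduced move \emph{stray} unless it continues a live path along its run. We first record what the proposition, when known for a path, implies about the next move.

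Suppose that move is stray and involves no reflection. Apply Proposition~\ref{death} to the vector of the path or, when there are two summands of different classes, to each summand. (In case (ii) the summands are $Ku_i$ and $w_i$.) The two classes are shifted equally, so the result is dead or is a sum of two dead vectors of different classes. A sum of two clean vectors of different classes is clean, since one dominates the other in every coordinate. Hence:
\begin{enumerate}
\item[(A)] A stray move from $C_i$, where $i\le21$, gives a clean vector.
\item[(B)] At $C_i$, where $i\le20$, the valuations of the three coordinates lie in one coset $\ell+\Lambda_{i-1}$, and this coset contains $\nu(K)$ if the path is live. After a stray move they lie in $\ell-\nu(\varepsilon_i)+\Lambda_{i-1}$.
\end{enumerate}

This already gives the inductive step for (i). A path that is not live ends with a stray move involving no reflection, and the vertices $G,C_1,\ldots,C_{20}$ can be entered only from $G,C_1,\ldots,C_{21}$. If the path has just one move, use \eqref{entry} with $s=h\lambda^k$.

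Now consider a live path ending at position $i$. For $2\le j\le21$, say that $w_j$ is \emph{marked} if it is dead and its class is contained in
$$\nu(K)-\nu(\varepsilon_{j-1})+\Lambda_{j-2}.$$
By Proposition~\ref{death}, if $w_j$ is marked then so are $w_{j+1},\ldots,w_{21}$, and at all later positions the vector is dead with the class of $w_{21}$. As $\nu(\varepsilon_{j-1})\in\Lambda_{j-1}\smallsetminus\Lambda_{j-2}$, assertion (ii) then holds at all positions from $j$ on.

\medskip\noindent\emph{Case 1: the last departure from $G$ is the first move of the path, or its syllable is not just $r_m$.} Then $w_0\sim E(s)$, where $s$ is $h\lambda^k$, or $g_1\lambda^k$ with $k\ne0$, or $\lambda^{m_{l-1}}$. In each case $|s|$ differs from $|g_1|$, $|\mu|$ and $|t|$. By \eqref{strength}, $Ku_0$ dominates $w_0$ in every coordinate. No cancellation occurs when the coordinates of $u_1$ are computed from $E(t)$, so the vector at position $1$ is close to $Ku_1$.

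By \eqref{entry} and \eqref{roots}, the roots of $w_1$ have valuations $\frac12$ and $\nu(s)\ne m$. Its coefficients have valuations in $\nu(K)+\Lambda_0$. So $w_2$ is marked, by Lemma~\ref{buffer}.

\medskip
In the remaining cases the path arrives at $G$ with the vector $w_0\sim E(g_1)$, applies $r_m$, and leaves again. It may have come to $G$ by following the beginning of the run backwards. Let $j$ be the largest integer with $1\le j\le i$ such that it came by crossing the first $j$ edges of the run in reverse, using the inverses of the run's syllables at positions $j-1,\ldots,1$. Then, for $1\le k\le j$, the incoming path had the vector $w_k$ just before it crossed back from position $k$.

For $k<\min(j,20)$, the incoming path arrived at $C_k$ with a clean vector, by (A). All three coordinates of that vector have size $\asymp\|w_{k+1}\|$. The path then applied $\tau^{-m}$, so $\|w_k\|\asymp T\|w_{k+1}\|$. Also $\|w_1\|\asymp\|w_0\|$, and \eqref{strength} gives $\|Ku_0\|\asymp|\theta|\,T^2\|w_0\|$. With \eqref{sizes} we obtain
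\begin{equation}\label{depth}
\frac{\|w_k\|}{\|Ku_k\|}\ \le\ \frac{c}{|\theta|\,T^{k+1}}\qquad\text{for }1\le k\le\min(j,20).
\end{equation}

\medskip\noindent\emph{Case 2: $j\ge20$.} By \eqref{depth} and Lemma~\ref{growth}, $\|w_i\|/\|Ku_i\|\le c/(|\theta|T^6)$. By \eqref{sizes}, the vector is close to $Ku_i$ provided $|\theta|$ exceeds a certain constant.

\medskip\noindent\emph{Case 3: $j\le19$ and $i\le j+1$.} The move from position $j$ to position $j+1$ multiplies the ratio in \eqref{depth} by at most $cT$. So $\|w_i\|/\|Ku_i\|\le c/(|\theta|T)$. By \eqref{sizes}, the vector is again close to $Ku_i$ provided $|\theta|$ exceeds a certain constant. These two conditions are the only ones we place on $\theta$.

\medskip\noindent\emph{Case 4: $j\le19$ and $i\ge j+2$.} We show that $w_{j+2}$ is marked. Let $\pi$ be the part of the path up to its arrival at $C_j$ on the way in. After $\pi$, the path applies some $\tau^k$, makes an excursion to $G$ and back through the in--port, applies $\tau^m$, and leaves by the out--port.

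Let $\ell+\Lambda_{j-1}$ be the coset that (B) assigns to $\pi$. The moves from $C_j$ down to $G$ are all stray. So, by (B), the valuations of the coordinates of $w_0$ lie in $\ell+\Lambda_j$. Then \eqref{strength} gives
\begin{equation}\label{classK}
\nu(K)\in\ell+\Lambda_j.
\end{equation}

Delete the excursion. That is, let $\pi'$ be $\pi$ followed by two moves: apply $\tau^{k+m}$ and leave $C_j$ by the out--port, and then apply $\tau^m$ and leave $C_{j+1}$ by the out--port. The vector of $\pi'$ is $w_{j+2}$. The path $\pi'$ is reduced. Otherwise $\pi$ would have arrived by the out--port and $k$ would equal $-m$, contrary to the maximality of $j$. As $\pi'$ has fewer reflections than our path, (A) and (B) apply to it and to its initial segments.

Whether or not the first of the two added moves is stray, (B) shows that the valuations on arrival at $C_{j+1}$ lie in $\ell+\Lambda_j$. The second added move is stray. For if it were not, then $\pi'$ would be following the run of $m$ through $C_j$ and $C_{j+1}$. So $\pi$ would have arrived by the in--port, with $k+m=m$, and our original path would not be reduced.

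By (A) and (B), $w_{j+2}$ is therefore clean, with class contained in $\ell-\nu(\varepsilon_{j+1})+\Lambda_j$. By \eqref{classK} it is marked.
\end{proof}

\end{document}
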